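\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Rm}{\mathfrak R}
\newcommand{\sD}{\mathsf D}
\newcommand{\sE}{\mathsf E}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\diag}{\operatorname{diag}}

\title[$m$-positive curvature operators and Milnor's conjecture]{$m$-positive curvature operators and Milnor's conjecture in dimension five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper we construct, for every $n\geq5$, a complete aspherical Riemannian $n$-manifold $M$ with
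$$\pi_1(M)\cong\Q,\qquad \Ric>0,\qquad \lambda_1+\cdots+\lambda_8>0,$$
where $\lambda_1\leq\lambda_2\leq\cdots$ are the eigenvalues of the curvature operator. In particular, Milnor's finite generation conjecture fails in dimension five. For $n\geq15$ it fails even under a curvature condition which, by the Bochner technique, forces a compact orientable manifold to be a real homology sphere.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $(M^n,g)$ be a Riemannian manifold with curvature operator $\Rm$. In the notation of Wang and Yang \cite[Theorem~1.8]{WY25}, the Weitzenb\"ock formula for a differential form $\varphi$ reads
\begin{equation}\label{wei}
\langle\Delta_d\varphi,\varphi\rangle=\langle D^*D\varphi,\varphi\rangle+\big\langle(\Rm\otimes\Id)\mathbb T_\varphi,\mathbb T_\varphi\big\rangle .
\end{equation}
The last term can be positive when $\Rm$ is not. One says that $\Rm$ is \emph{$m$-positive} if its $m$ smallest eigenvalues have positive sum. Petersen and Wink \cite{PW21} proved that a compact orientable manifold with $\lceil n/2\rceil$-positive curvature operator is a real homology sphere; see \cite[Section~6]{WY25} for a treatment based on \eqref{wei}. For refinements and K\"ahler analogues, we refer to \cite{BNPSW25,WY25,Win26}.

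These results raise the question of how much of the topology of positive curvature survives when $m$ is small compared with $n$. Compact manifolds with $2$-positive curvature operator are diffeomorphic to space forms \cite{BW08}. A complete noncompact manifold with positive curvature operator is diffeomorphic to $\R^n$ \cite{GM69}.

At the other end, $(n-1)$-positivity implies $\Ric>0$. Milnor \cite{Mil68} conjectured that a complete manifold with $\Ric\geq0$ has finitely generated fundamental group. This is true in dimension three \cite{Liu13,Pan20}, and Wilking \cite{Wil00} reduced the general problem to abelian groups. Bru\`e, Naber and Semola disproved the conjecture in dimension seven \cite{BNS25} and then in dimension six \cite{BNS23}. Their fundamental groups are subgroups of $\Q/\Z$, and their work leaves dimensions four and five open.

In this paper we show that finite generation already fails for $m=8$, in every dimension $n\geq5$. The same construction disproves Milnor's conjecture in dimension five.

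\subsection{Complete manifolds with $8$-positive curvature operator}

\begin{thm}\label{main}
Let $n\geq5$ and let $\Gamma$ be a nontrivial subgroup of $\Q$. There exists a complete Riemannian $n$-manifold $M$ such that
\begin{enumerate}
\item $\pi_1(M)\cong\Gamma$ and the universal cover of $M$ is contractible;
\item the Ricci curvature of $M$ is positive;
\item the curvature operator of $M$ is $8$-positive.
\end{enumerate}
\end{thm}

\begin{cor}\label{five}
There is a complete $5$-manifold with positive Ricci curvature whose fundamental group is not finitely generated.
\end{cor}

\begin{cor}\label{PW}
For every $n\geq15$ there is a complete $n$-manifold with $\lceil n/2\rceil$-positive curvature operator and fundamental group $\Q$.
\end{cor}

\noindent We are not aware of an earlier counterexample to Milnor's conjecture that is five-dimensional, or aspherical, or has $m$-positive curvature operator with $m$ independent of the dimension. We do not settle dimension four, and we do not claim that $8$ is optimal. Our examples are noncompact, so they do not decide whether compact manifolds with $\lceil n/2\rceil$-positive curvature operator are space forms.

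\subsection{Two operations on model ends}

The manifold $M$ is an increasing union of solid tori $B^{n-1}\times S^1$, each of which winds a prescribed number of times around the next. To describe the metrics, we fix $n\geq5$ and set
\begin{equation}
\eta=\tfrac45,\qquad s(y)=y(1+y^2)^{-1/20}.
\end{equation}
For $\alpha\in\R$ and $T>0$, let $W_{\alpha,T}$ be the quotient of $\R\times\C\times\R$ by the screw motion $(y,z,t)\mapsto(y,e^{i\alpha}z,t+T)$. We write $z=xe^{i\theta}$ with $x\geq0$. A metric $g$ on $W_{\alpha,T}$ is \emph{even} if it is invariant under $y\mapsto-y$ and has the form $dy^2+g_y$ near $\{y=0\}$. In this case
\begin{equation}\label{hat}
\widehat g=g+s(y)^2g_{S^{n-4}}
\end{equation}
is a smooth metric on the $n$-manifold $\widehat W_{\alpha,T}=(\R^{n-3}\times\C\times\R)/\Z$, where $y$ is now the radial coordinate of $\R^{n-3}$.

For $\delta\geq0$, define $R=R_\delta(y,x)>0$ away from $y=x=0$ by
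$$y^2R^{-2}+x^2R^{-2-2\delta}=1,$$
and put $R_\delta(0,0)=0$. The model metric is
\begin{equation}
G_\delta=dy^2+R^{-2\delta}|dz|^2+R^{-2\eta\delta}dt^2 .
\end{equation}
The dilation
\begin{equation}\label{dil}
(y,z,t)\longmapsto(\Lambda y,\Lambda^{1+\delta}z,\Lambda^{1+\eta\delta}t)
\end{equation}
multiplies $R$ by $\Lambda$ and $G_\delta$ by $\Lambda^2$.

We call a smooth even metric $g$ on $W_{\alpha,T}$ \emph{$\delta$-standard} if $g=G_\delta$ outside a compact set, and $\widehat g$ has positive Ricci curvature and $8$-positive curvature operator. Then $\widehat g$ is complete, because $R$ is proper and, by \eqref{dil}, has bounded gradient on the end.

The first operation removes the rotation $\alpha$ from the end.

\begin{thm}\label{untwist}
There is $\delta_0>0$ with the following property. Let $g$ be a $\delta$-standard metric on $W_{\alpha,T}$ with $0<\delta\leq\delta_0$, and let $\mathcal K\subset W_{\alpha,T}$ be compact. Then there is a $\delta$-standard metric $g'$ on $W_{0,T}$ such that the diffeomorphism
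$$\Psi:W_{\alpha,T}\to W_{0,T},\qquad \Psi(y,z,t)=(y,e^{-i\alpha t/T}z,t),$$
satisfies $\Psi^*g'=g$ on $\mathcal K$.
\end{thm}

The second operation applies to an end without rotation. It adjoins a $k$-th root of the generator of the fundamental group.

\begin{thm}\label{branch}
\begin{enumerate}
\item For every sufficiently small $\delta>0$ there is a $\delta$-standard metric on some $W_{0,T}$.
\item For every integer $k\geq1$ there is $\delta_k\in(0,\delta_0]$ with the following property. Let $g$ be a $\delta$-standard metric on $W_{0,T}$ with $0<\delta\leq\delta_k$, and let $\rho>0$. Then there are a $\frac\delta2$-standard metric $g'$ on some $W_{2\pi/k,T'}$ and an isometric embedding
$$\big(\{R\leq\rho\},\widehat g\big)\longrightarrow\big(\widehat W_{2\pi/k,T'},\widehat{g'}\big)$$
which induces multiplication by $k$ on $\pi_1\cong\Z$.
\end{enumerate}
\end{thm}

The scheme of alternately gluing copies of a manifold and untwisting a group action is due to Bru\`e, Naber and Semola \cite{BNS25,BNS23}. They untwist finite cyclic actions on $S^3\times S^3$ and $S^3\times S^2$. Here the action is an infinite cyclic group of screw motions. We collapse the plane $\C$ to a cigar much thinner than the $t$-circle, change the rotation angle while it is thin, and then open the plane again.

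Slowly shrinking fibers over a paraboloid-like base go back to Nabonnand \cite{Nab80} and Wei \cite{Wei88}, and anisotropic dilations such as \eqref{dil} occur in the work of Pan and Wei \cite{PaW22}. Nested solid tori, in the form of the dyadic solenoid complement, are discussed in connection with Milnor's conjecture in \cite{SS08}. The correction $u$ in Section~\ref{s4} is modeled on Calabi's ansatz.

\section{The curvature operator of torus-invariant metrics}

In an orthonormal frame we write $\Rm_{ij,kl}=\langle\Rm(e_i\wedge e_j),e_k\wedge e_l\rangle$, so that $\Rm_{ij,ij}$ is a sectional curvature. Inequalities between symmetric operators are inequalities of quadratic forms, and a scalar stands for that multiple of the identity.

Let $(Q,h_Q)$ be a surface with Gauss curvature $K_Q$, and let $F>0$, $H>0$ and $\omega$ be functions on $Q$. Consider
\begin{equation}
h=h_Q+F^2(d\theta+\omega\,dt)^2+H^2dt^2 .
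\end{equation}
Extend an orthonormal frame $e_1,e_2$ of $Q$ by $e_3=F^{-1}\partial_\theta$ and $e_4=H^{-1}(\partial_t-\omega\partial_\theta)$. Put
$$\phi=d\log F,\qquad\psi=d\log H,\qquad\xi=\frac F{2H}\,d\omega,\qquad A_i=\begin{pmatrix}\phi_i&\xi_i\\ \xi_i&\psi_i\end{pmatrix}.$$
A semicolon denotes covariant differentiation on $Q$.

\begin{lemma}\label{torus}
For $i,j\in\{1,2\}$, the curvature operator of $h$ satisfies
\begin{align*}
\Rm_{12,12}&=K_Q, & \Rm_{34,34}&=-\langle\phi,\psi\rangle+|\xi|^2,\\
\Rm_{i3,j3}&=-\frac{F_{;ij}}F+\xi_i\xi_j, & \Rm_{i4,j4}&=-\frac{H_{;ij}}H-3\xi_i\xi_j,
\end{align*}
$$\Rm_{i3,j4}=-\frac F{2H}\omega_{;ij}-2\phi_i\xi_j-\phi_j\xi_i+\psi_i\xi_j,\qquad \Rm_{12,34}=\Rm_{13,24}-\Rm_{23,14}.$$
Components with an odd number of indices in $\{3,4\}$ vanish. Moreover, a function $u$ on $Q$ has Hessian
\begin{equation}\label{hess}
\nabla^2u=(u_{;ij})\oplus(u_1A_1+u_2A_2).
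\end{equation}
\end{lemma}

\begin{proof}
The vanishing follows from the isometry $(\theta,t)\mapsto(-\theta,-t)$. Let $\gamma_{ab}$ be the Gram matrix of $\partial_\theta,\partial_t$. The copies of $Q$ are totally geodesic, and $\nabla_{e_i}\partial_a=\frac12\gamma^{-1}(e_i\gamma)\partial_a$. After a linear change of $\theta$, we may assume that $\omega=0$ at the point considered. There $\frac12\gamma^{-1}(e_i\gamma)$ has matrix $A_i$ in the frame $e_3,e_4$. This gives \eqref{hess}. The orbits are flat, so the Gauss equation gives $\Rm_{34,34}=-\det A_1-\det A_2$. In normal coordinates on $Q$, one has
$$\langle\Rm(e_i\wedge\partial_a),e_j\wedge\partial_b\rangle=-\langle\nabla_i\nabla_j\partial_a,\partial_b\rangle=-\tfrac12(\gamma_{ab})_{;ij}+\langle A_j\partial_a,A_i\partial_b\rangle .$$
Substituting $\gamma_{\theta\theta}=F^2$, $\gamma_{\theta t}=F^2\omega$ and $\gamma_{tt}=H^2+F^2\omega^2$ gives the three mixed formulas. The formula for $\Rm_{12,34}$ is the Bianchi identity.
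\end{proof}

We shall apply the lemma with
\begin{equation}\label{special}
h_Q=dy^2+e^{2v}dx^2,\quad F=e^vf,\quad H=e^{\eta v},\quad e_1=\partial_y,\quad e_2=e^{-v}\partial_x,
\end{equation}
where $v$ and $f$ are functions of $(y,x)$. We write $\partial^2$ for the Euclidean Hessian. Since $e_2F=f_x+v_xf$, at a point where $v=0$ one finds
\begin{equation}\label{Fij}
\begin{aligned}
K_Q&=-v_{yy}-v_y^2,\qquad (H_{;ij}/H)=\eta\,\partial^2v+O(|dv|^2),\\
F_{;11}/F&=f_{yy}/f+v_{yy}+v_y(v_y+2f_y/f),\\
F_{;12}/F&=f_{xy}/f+v_{xy}+v_xf_y/f,\\
F_{;22}/F&=f_{xx}/f+v_{xx}+v_xf_x/f+v_y(v_y+f_y/f).
\end{aligned}
\end{equation}

Next, for a function $v$ on an open subset of $\R\times\C=\R^3$, let
\begin{equation}
g_v=dy^2+e^{2v}|dz|^2+e^{2\eta v}dt^2 .
\end{equation}
In the normalized coordinate frame, the curvature operator of $g_v$ is a smooth function of the $2$-jet of $v$. Its linearization at the flat metric $v=0$ involves only second derivatives, and we denote it by $\sD(-\partial^2v)$. Thus $\sD$ is a linear map from symmetric $3\times3$ matrices to symmetric operators on $\Lambda^2\R^4$, equivariant under rotations of $\C$.

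If $v$ depends only on $(y,x)$, its Hessian on $\R^3$ is the direct sum of its Hessian in $(y,x)$ and $v_x/x$. Take $f=x$ and $\omega=0$ above. It follows that for a symmetric $2\times2$ matrix $B'$ and $\tau\in\R$, the operator $\sD(B'\oplus\tau)$ is block diagonal, with blocks
\begin{equation}\label{D}
\begin{array}{llll}
B'_{11}&\text{on }e_1\wedge e_2,\qquad&B'+\diag(0,\tau)&\text{on }(e_1\wedge e_3,\ e_2\wedge e_3),\\[2pt]
\eta\tau&\text{on }e_3\wedge e_4,&\eta B'&\text{on }(e_1\wedge e_4,\ e_2\wedge e_4).
\end{array}
\end{equation}
Every symmetric matrix of rank one has the form $B'\oplus0$ after a rotation of $\C$. Hence
\begin{equation}\label{mono}
B\geq0\ \Longrightarrow\ \sD(B)\geq0,\qquad\text{and}\qquad\sD(\Id)\leq2 .
\end{equation}

\section{A positivity criterion for curvature operators}

In this section we reduce the curvature conditions on $\widehat g$ to three inequalities for the four-dimensional metric $g$. We begin with a family of profiles which will be used twice. For constants $w>0$ and $0\leq\nu\leq1$, let
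$$f(x)=x\Big(1+\frac{x^2}{w^2}\Big)^{-\nu/2},\qquad\ell=\frac{x^2}{w^2+x^2}.$$
Since $x\ell'=2\ell(1-\ell)$, differentiation gives
\begin{equation}\label{profile}
\tau:=\frac{xf'}f=1-\nu\ell\in[0,1],\qquad K:=-\frac{f''}f=\frac{\nu\big(\tau+2(1-\ell)\big)}{w^2+x^2}\geq\frac{\nu(1-\nu)}{w^2+x^2}.
\end{equation}
The function $s$ is the case $w=1$, $\nu=\frac1{10}$. As $s\leq y$ and $0<s'\leq1-\frac\ell{10}$ for $y>0$, we obtain
\begin{equation}\label{s}
\frac9{10}\leq\frac{ys'}s\leq1,\qquad-\frac{s''}s\geq\frac9{100(1+y^2)},\qquad\frac{1-s'^2}{s^2}\geq\frac1{10(1+y^2)}.
\end{equation}

Let $\mathcal C$ be the set of symmetric operators $\sE$ on $\Lambda^2\R^n$ which are $8$-positive and whose Ricci contraction $X\mapsto\sum_i\langle\sE(X\wedge e_i),X\wedge e_i\rangle$ is positive definite. It is an open convex $O(n)$-invariant cone, and it is preserved by adding nonnegative operators.

Let $\mathcal B_0$ consist of the matrices which, after a rotation of $\C$, have the form $B'\oplus0$, where $B'$ has eigenvalues $1$ and $-1$. Let $\mathcal B$ be the convex hull of $\mathcal B_0$. It is compact. Put $J=\diag(0,1,1,\eta)$. For $B\in\mathcal B$, define
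$$\sE(B)=\sD(B)\ \oplus\ \Big(\big(40\,e_1\otimes e_1+\tfrac9{10}J\big)\otimes\Id\Big)\ \oplus\ 40$$
on $\Lambda^2\R^n=\Lambda^2\R^4\oplus(\R^4\otimes\R^{n-4})\oplus\Lambda^2\R^{n-4}$.

\begin{lemma}\label{alg}
There is $\kappa\in(0,1)$ such that $\sE(B)-\kappa\in\mathcal C$ for all $B\in\mathcal B$.
\end{lemma}

\begin{proof}
By compactness, convexity and equivariance, it suffices to show that $\sE(B'\oplus0)\in\mathcal C$ when $B'$ has eigenvalues $\pm1$. By \eqref{D}, four eigenvalues of this operator are $B'_{11}\geq-1$, $-1$, $-\eta$ and $0$. All the others are at least $\frac9{10}\eta=\frac{18}{25}$. So the sum of the eight smallest is at least
$$-2-\tfrac45+4\cdot\tfrac{18}{25}=\tfrac2{25}>0 .$$
The Ricci contraction is diagonal except for its $(1,2)$ entry. Using $\operatorname{tr}B'=0$ and $n-4\geq1$, we get
\begin{gather*}
\Ric_{11}\geq(2+\eta)B'_{11}+40>37,\qquad\Ric_{22}\geq\eta B'_{22}+\tfrac9{10}\geq\tfrac1{10},\\
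|\Ric_{12}|=(1+\eta)|B'_{12}|\leq\tfrac95,\qquad\Ric_{33}\geq\tfrac9{10},\qquad\Ric_{44}\geq\tfrac{18}{25}.
\end{gather*}
The remaining diagonal entries are at least $40$. Since $\frac{37}{10}>\frac{81}{25}$, the Ricci contraction is positive definite.
\end{proof}

We fix this $\kappa$ from now on.

\begin{prop}\label{criterion}
Let $g$ be an even metric on an open set $U$, and let $\mu$ be a continuous function on $U$ with
\begin{equation}\label{mu}
0<\mu\leq\frac1{500(1+y^2)} .
\end{equation}
Suppose that at each point of a dense subset of $U\cap\{y>0\}$ there are $B\in\mathcal B$ and an orthonormal frame, with $e_1$ parallel to $\nabla y$, such that
\begin{equation}\label{three}
\Rm_g\geq\mu\big(\sD(B)-\kappa\big),\qquad-\frac{\nabla^2y}y\geq\mu(J-\kappa),\qquad0\leq|\nabla y|^2-1\leq\kappa\mu y^2 .
\end{equation}
Then the curvature operator of $\widehat g$ lies in $\mathcal C$ at every point over $U$.
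\end{prop}

\begin{proof}
The curvature operator of the warped product \eqref{hat} is block diagonal. Its blocks are $\Rm_g$, $(-\nabla^2s/s)\otimes\Id$ and $(1-|\nabla s|^2)/s^2$. By \eqref{s}, \eqref{mu} and \eqref{three},
\begin{align*}
-\frac{\nabla^2s}s&=-\frac{s''}s\,dy\otimes dy+\frac{ys'}s\Big(-\frac{\nabla^2y}y\Big)\geq\mu\big(40\,e_1\otimes e_1+\tfrac9{10}J-\kappa\big),\\
\frac{1-|\nabla s|^2}{s^2}&=\frac{1-s'^2}{s^2}-\frac{s'^2}{s^2}\big(|\nabla y|^2-1\big)\geq\mu(40-\kappa).
\end{align*}
Hence $\Rm_{\widehat g}\geq\mu(\sE(B)-\kappa)$ on a dense set. Since $\mathcal B$ and $O(n)$ are compact, such an inequality holds, for some frame and some $B$, at every point. Now apply Lemma~\ref{alg}.
\end{proof}

The inequalities \eqref{three} are unchanged by the rescaling
\begin{equation}\label{scale}
(g,y,\mu)\longmapsto(\Lambda^2g,\Lambda y,\Lambda^{-2}\mu),
\end{equation}
and \eqref{mu} is preserved when $\Lambda\geq1$.

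\section{Proof of Theorem \ref{untwist}}\label{s4}

In this section $0<\delta\leq10^{-3}$, and the constants in $O(\cdot)$ are absolute. In particular, they do not depend on $\alpha$, $T$ or $\mathcal K$. Put $\sigma=\log R$. Fix a smooth function $\chi:\R\to[0,1]$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$.

\medskip\noindent\emph{Step 1. The metric.}
Choose $\Omega\geq1$ with $|\alpha/T|\,(|\chi'|+|\chi''|)\leq\Omega$, and set
$$w=\delta^2/\Omega,\qquad q=\tfrac12\log(1+x^2/w^2).$$
Since $x\leq R^{1+\delta}$, there is a constant $C_w$ such that $1+q\leq C_w\sigma$ for $\sigma\geq1$. For $\varepsilon>0$, define
$$\vartheta(\sigma)=\tfrac\pi2\,\chi(\varepsilon\log\sigma-1)\,\chi(4-\varepsilon\log\sigma)\quad\text{for }\sigma>1,$$
and $\vartheta=0$ otherwise. Then $|\vartheta'|+|\vartheta''|=O(\varepsilon/\sigma)$ for small $\varepsilon$. We take $\varepsilon$ so small that
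\begin{equation}\label{slow}
(1+q)\big(|\vartheta'|+|\vartheta''|\big)\leq\delta^2 .
\end{equation}
We also require that the region $\mathcal U=\{\sigma>e^{1/\varepsilon}-1\}$ be disjoint from $\mathcal K$, that $g=G_\delta$ on $\mathcal U$, and that $\vartheta=\frac\pi2$ on some interval $[\sigma_0-2,\sigma_0+3]$. Define
\begin{gather*}
\nu=\sin^2\vartheta,\qquad f=xe^{-\nu q},\qquad\omega=-\frac\alpha T\,\chi(\sigma-\sigma_0),\\
\zeta=\chi(\sigma-\sigma_0+1)\,\chi(\sigma_0+2-\sigma)\,\chi(4|y|/R-1),\\
u=C_1\Omega\,\zeta\,R^{-1-(2-\eta)\delta}\,w\sqrt{w^2+x^2},
\end{gather*}
where $C_1$ is the absolute constant in \eqref{error} below. On $\{R>0\}$, set
\begin{equation}\label{h}
\begin{gathered}
h=dy^2+R^{-2\delta}\big(dx^2+f^2(d\theta+\omega\,dt)^2\big)+R^{-2\eta\delta}dt^2,\\
\widetilde g=e^{-2u}h .
\end{gathered}
\end{equation}

These metrics are smooth across $x=0$. Indeed, $R$ and $q$ are smooth functions of $(y,x^2)$, the function $q$ vanishes at $x=0$, and
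$$dx^2+f^2(d\theta+\omega\,dt)^2=|dz+i\omega z\,dt|^2+\frac{e^{-2\nu q}-1}{x^2}\,(x^2d\theta+\omega x^2dt)^2 .$$
The metric $\widetilde g$ is even, since $u$ vanishes near $y=0$. It is invariant under rotations of $z$ and translations of $t$, so it descends to $W_{\alpha,T}$. It equals $G_\delta$ for $\sigma\leq e^{1/\varepsilon}$, and it equals $\Psi^*G_\delta$ for $\sigma\geq e^{4/\varepsilon}$. We define $g'$ by
$$\Psi^*g'=\widetilde g\ \text{ on }\mathcal U,\qquad\Psi^*g'=g\ \text{ elsewhere}.$$
The function $\mu=\delta R^{-2}$ satisfies \eqref{mu} on $\{R>1\}$. By Proposition~\ref{criterion}, it remains to verify \eqref{three} for $\widetilde g$ at points with $R>1$ and $x,y>0$.

\medskip\noindent\emph{Step 2. Normalization.}
Fix such a point, and let $\Lambda$ be the value of $R$ there. Pull back by \eqref{dil} and divide the metrics by $\Lambda^2$. The formulas for $h$ and $u$ keep their form, with the functions of $\sigma$ translated and with
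$$w\mapsto\Lambda^{-1-\delta}w,\qquad(\omega,\Omega)\mapsto\Lambda^{1+\eta\delta}(\omega,\Omega).$$
By \eqref{scale}, we may therefore assume that the point lies on $\{R=1\}=\{x^2+y^2=1\}$, that \eqref{slow} holds, and that
\begin{equation}\label{thin}
w\leq1,\qquad\Omega w\leq\delta^2,\qquad|\omega'|+|\omega''|\leq\Omega .
\end{equation}
Here primes denote derivatives in $\sigma$.

Near the unit circle, $\sigma$ is smooth in $(y,x,\delta)$ and even in $y$ and in $x$. For $\delta=0$ it equals $\frac12\log(x^2+y^2)$. Thus, at our point,
\begin{equation}\label{sigma}
\frac{\sigma_y}y=1+O(\delta),\qquad\frac{\sigma_x}x=1+O(\delta),\qquad\partial^2\sigma=B'+O(\delta),
\end{equation}
where $B'=\Id-2(y,x)\otimes(y,x)$. Put $B=B'\oplus0\in\mathcal B_0$. The metric $h$ is of the form \eqref{special} with $v=-\delta\sigma$. In Lemma~\ref{torus}, write $\Rm_h=\Rm^0+\Rm^1$, where $\Rm^1$ collects the terms containing $\xi$ or $\omega_{;ij}$. Let $Z=\sum_{i<j}Z_{ij}\,e_i\wedge e_j$ be a unit $2$-vector.

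\medskip\noindent\emph{Step 3. Collapsing and opening the plane.}
Let $\tau$ and $K$ be the expressions in \eqref{profile}, with $\nu$ frozen at our point. By \eqref{slow}, we have $(1+q)(|\nu'|+|\nu''|)=O(\delta^2)$. Differentiate $\log f=\log x-\nu q$, and use \eqref{sigma} and $0\leq xq_x\leq1$. This gives
\begin{equation}\label{df}
\begin{gathered}
\frac{f_y}f=O(\delta^2y),\qquad\frac{f_x}f=\frac\tau x+O(\delta^2x),\qquad\frac{f_{yy}}f=O(\delta^2),\\
\frac{f_{xx}}f=-K+O(\delta^2),\qquad\frac{f_{xy}}f=-\nu'\sigma_y\Big(q_x+\frac{\tau q}x\Big)+O(\delta^2).
\end{gathered}
\end{equation}
The last expression need not be small, but it is controlled by $K$. Treating $x\leq w$ and $x\geq w$ separately, one sees that
$$q_x+\frac qx\leq\frac{2(1+q)}{\sqrt{w^2+x^2}} .$$
Also $|\nu'|=2\sqrt{\nu(1-\nu)}\,|\vartheta'|$. By \eqref{profile} and \eqref{slow}, it follows that $f_{xy}/f=O\big(\delta^2(1+\sqrt K)\big)$. Consequently,
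$$2\Big|\frac{f_{xy}}fZ_{13}Z_{23}\Big|\leq\tfrac12KZ_{23}^2+O(\delta^2).$$
Insert \eqref{sigma} and \eqref{df} into \eqref{Fij}, and note that $-v_xf_x/f=\delta\tau+O(\delta^2)$. Comparing with \eqref{D}, we obtain
$$\langle\Rm^0Z,Z\rangle=\delta\langle\sD(B'\oplus\tau)Z,Z\rangle+KZ_{23}^2-2\frac{f_{xy}}fZ_{13}Z_{23}+O(\delta^2).$$
Since $\tau\geq0$, this implies
\begin{equation}\label{R0}
\langle\Rm^0Z,Z\rangle\geq\delta\langle\sD(B)Z,Z\rangle+\tfrac12KZ_{23}^2-O(\delta^2).
\end{equation}

\medskip\noindent\emph{Step 4. Changing the rotation angle.}
Outside the supports of $d\omega$ and $u$, one has $\Rm_{\widetilde g}=\Rm^0$. Near these supports $\nu\equiv1$, so
\begin{equation}\label{cigar}
f=\frac{wx}{\sqrt{w^2+x^2}}\leq w,\qquad K=\frac{3w^2}{(w^2+x^2)^2},\qquad f_x=\frac{w^3}{(w^2+x^2)^{3/2}}\leq w\sqrt K .
\end{equation}
By \eqref{thin}, both $\xi$ and $\frac F{2H}\omega_{;ij}$ are $O(\Omega f)=O(\delta^2)$. Moreover, $\phi_1$, $\psi_1$, $\psi_2$ and $\phi_2-f_x/f$ are $O(\delta)$. So all terms of $\Rm^1$ are $O(\delta^2)$, except for the multiples of $\phi_2\xi_j=O(\Omega f_x+\delta^2)$. By Lemma~\ref{torus}, the only component involving $e_1\wedge e_4$ which contains such a term is $\Rm^1_{23,14}$. Hence there is an absolute constant $C_1$ with
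\begin{equation}\label{error}
\langle\Rm^1Z,Z\rangle\geq-C_1\Omega f_x\big(1-Z_{14}^2+|Z_{23}Z_{14}|\big)-O(\delta^2).
\end{equation}
This estimate concerns $h$ only, so the use of $C_1$ in the definition of $u$ is not circular. Since $\Omega f_x\leq\delta^2\sqrt K$, we have
\begin{equation}\label{cross}
C_1\Omega f_x|Z_{23}Z_{14}|\leq\tfrac12KZ_{23}^2+O(\delta^4).
\end{equation}

The conformal factor absorbs the remaining term of \eqref{error}. The function $w\sqrt{w^2+x^2}$ is $O(w)$, and its derivative is $f$. The factor $\zeta R^{-1-(2-\eta)\delta}$ is even in $x$ and has bounded derivatives near the unit circle, so its $x$-derivative is $O(x)$. Using \eqref{hess}, \eqref{thin} and $xf_x/f\leq1$, we find
\begin{equation}\label{u}
|u|+|du|=O(\delta^2),\qquad\nabla^2u=C_1\Omega\zeta f_x\,\diag(0,1,1,0)+O(\delta^2).
\end{equation}
In the frame $e^ue_i$, the curvature operator of $\widetilde g=e^{-2u}h$ is $e^{2u}(\Rm_h+\mathsf S)$, where
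$$\mathsf S(X\wedge Y)=SX\wedge Y+X\wedge SY,\qquad S=\nabla^2u+du\otimes du-\tfrac12|du|^2 .$$
Every coordinate plane other than $e_1\wedge e_4$ contains $e_2$ or $e_3$. Therefore
\begin{equation}\label{gain}
\langle\mathsf SZ,Z\rangle\geq C_1\Omega\zeta f_x(1-Z_{14}^2)-O(\delta^2).
\end{equation}
Off the support of $d\omega$, we have $\Rm^1=0$. On that support, either $\zeta=1$ or $y<\frac12$. In the second case $x>\frac12$, and so $\Omega f_x\leq8\Omega w^3=O(\delta^2)$. Combining \eqref{R0} with \eqref{error}--\eqref{gain}, we conclude that in all cases
\begin{equation}\label{final1}
\Rm_{\widetilde g}\geq\delta\,\sD(B)-O(\delta^2).
\end{equation}

\medskip\noindent\emph{Step 5. The function $y$.}
By \eqref{hess}, the Hessian of $y$ with respect to $h$ is $\diag(0,v_y)\oplus A_1$. Here $v_y=-\delta y+O(\delta^2y)$, while $f_y/f$ and $\xi_1$ are $O(\delta^2y)$. Passing to $\widetilde g$ changes this Hessian by $O(\delta^2)$, and only where $y\geq\frac14$. Also $|\nabla y|^2=e^{2u}$ for $\widetilde g$, and $u\geq0$. Thus, with respect to $\widetilde g$,
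\begin{equation}\label{final2}
-\frac{\nabla^2y}y=\delta J+O(\delta^2),\qquad0\leq|\nabla y|^2-1=O(\delta^2y^2).
\end{equation}
Choose $\delta_0\leq10^{-3}$ to be a sufficiently small multiple of $\kappa$. For $\delta\leq\delta_0$, \eqref{final1} and \eqref{final2} give \eqref{three} with $\mu=\delta$. This proves Theorem~\ref{untwist}.\qed

\medskip
The same computation with $\nu=\omega=u=0$ gives the following.

\begin{lemma}\label{model}
For $0<\delta\leq\delta_0$, the curvature operator of $\widehat{G_\delta}$ lies in $\mathcal C$ on $\{R>1\}$.
\end{lemma}

\section{Proofs of Theorem \ref{branch} and Theorem \ref{main}}

Write $P=(y,z)\in\R^3$. If $V$ is smooth and even in $y$, then $a_V=V_y/y$ is smooth. We call $V$ \emph{admissible} if, at every point of its domain,
\begin{equation}\label{adm}
a_V>0\qquad\text{and}\qquad\partial^2V\geq a_V\big(B-\tfrac\kappa4\big)\quad\text{for some }B\in\mathcal B .
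\end{equation}

\begin{lemma}\label{potential}
Let $k\geq1$ and $p_j=(0,e^{2\pi ij/k})$ for $1\leq j\leq k$. There is an admissible function $V$ on $\R^3\setminus\{p_1,\dots,p_k\}$, invariant under $z\mapsto e^{2\pi i/k}z$, such that
$$V=\log|P-p_j|+c\ \text{ near }p_j,\qquad V=\tfrac12\log|P|+c'\ \text{ near infinity},$$
for some constants $c,c'$. There is also an admissible function on all of $\R^3$ which has this form near infinity.
\end{lemma}

\begin{proof}
If $N\in\R^3$ and $|N|\leq1$, then $\Id-2N\otimes N\geq B$ for some $B\in\mathcal B_0$. To see this, rotate $\C$ so that $N$ lies in the span of $e_1$ and $e_2$. Now let
$$V_0=\sum_j\log|P-p_j|,\qquad a_j=|P-p_j|^{-2},\qquad N_j=\frac{P-p_j}{|P-p_j|}.$$
Then $a_{V_0}=\sum_ja_j$ and $\partial^2V_0=\sum_ja_j(\Id-2N_j\otimes N_j)$. By convexity, $\partial^2V_0\geq a_{V_0}B$ for some $B\in\mathcal B$. Hence $V_0+\varphi$ satisfies \eqref{adm} wherever $|\partial^2\varphi|+|a_\varphi|$ is a sufficiently small multiple of $a_{V_0}$, for $\varphi$ even in $y$.

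Near $p_j$ we have $V_0=\log|P-p_j|+c+\varphi_j$, where $\varphi_j$ is smooth, even in $y$, and vanishes at $p_j$. Multiply $\varphi_j$ by $\chi(|P-p_j|/r-1)$. On $\{|P-p_j|\leq2r\}$ this changes $\partial^2V_0$ and $a_{V_0}$ by $O(r^{-1})$, whereas $a_{V_0}\geq(2r)^{-2}$. So the result is admissible for small $r$.

Near infinity we have $V_0=k\log|P|+\varphi_\infty$, with $\partial^l\varphi_\infty=O(|P|^{-1-l})$. Multiply $\varphi_\infty$ by $\chi(2-|P|/r')$. On $\{r'\leq|P|\leq2r'\}$ the change is $O(r'^{-3})$, whereas $a_{V_0}$ is comparable to $r'^{-2}$. So the result is admissible for large $r'$. It equals $k\log|P|$ for $|P|\geq2r'$.

Further out, continue it as $V=U(\log|P|)$. Then
$$a_V=\frac{U'}{|P|^2},\qquad\partial^2V=a_V\Big(\Id-2N\otimes N+\frac{U''}{U'}N\otimes N\Big),\qquad N=\frac P{|P|}.$$
This is admissible provided $U'>0$ and $|U''|\leq\frac\kappa4U'$. Under these constraints, $U'$ can pass from $k$ to $\frac12$ over a finite interval.

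For the last assertion, start from $V_0=\frac12\log(1+|P|^2)$. It satisfies $\partial^2V_0=a_{V_0}(\Id-2N\otimes N)$ with $N=P/\sqrt{1+|P|^2}$. Modify it near infinity in the same way.
\end{proof}

\begin{proof}[Proof of Theorem \ref{branch}]
We first prove (2). Let $V$ be given by Lemma~\ref{potential}. Choose $r_1$ small and $r_2$ large, so that $V$ has the stated forms on $\{|P-p_j|\leq3r_1\}$ and on $\{|P|\geq r_2/3\}$. Using fixed radial cut-off functions in these regions, modify $V$ to a function $V_\delta$ such that
\begin{align*}
V_\delta&=\log R_\delta\big(y,e^{-\delta c}|z-e^{2\pi ij/k}|\big)+c&&\text{for }|P-p_j|\leq2r_1,\\
V_\delta&=\tfrac12\log R_{\delta/2}\big(y,e^{-\delta c'}|z|\big)+c'&&\text{for }|P|\geq r_2/2 .
\end{align*}
Then $V_\delta$ is smooth in $(P,\delta)$, has the symmetries of $V$, and equals $V$ when $\delta=0$. Put $v=-\delta V_\delta$, and consider $g_v$ over the region
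$$\mathcal N=\{|P|<r_2\}\setminus\bigcup_j\{|P-p_j|\leq r_1\}.$$
Its closure is a compact subset of the domain of $V$. On $\mathcal N$, with constants depending only on $V$, \eqref{mono} and \eqref{adm} give
\begin{gather*}
\Rm_{g_v}=\delta\,\sD(\partial^2V)+O(\delta^2)\geq\delta a_V\big(\sD(B)-\tfrac\kappa2\big)-O(\delta^2),\\
-\frac{\nabla^2y}y=-\frac{v_y}yJ=\delta a_VJ+O(\delta^2),\qquad|\nabla y|=1 .
\end{gather*}
Thus there is $\delta_k\in(0,\delta_0]$ such that \eqref{mu} and \eqref{three} hold on $\mathcal N$ with $\mu=\delta a_V$, whenever $0<\delta\leq\delta_k$. By \eqref{scale}, they also hold for the metric $\Lambda^2g_v$ and the function $\Lambda y$, for every $\Lambda\geq1$.

On the punctured tube $\{0<|P-p_k|<2r_1\}\times\R$, the metric $\Lambda^2g_v$ equals $G_\delta$ in the coordinates
\begin{equation}\label{inner}
\big(\Lambda y,\ \Lambda^{1+\delta}e^{-\delta c}(z-1),\ \Lambda^{1+\eta\delta}e^{-\eta\delta c}t\big).
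\end{equation}
On $\{|P|>r_2/2\}\times\R$, it equals $G_{\delta/2}$ in the coordinates
\begin{equation}\label{outer}
\big(\Lambda y,\ \Lambda^{1+\delta/2}e^{-\delta c'}z,\ \Lambda^{1+\eta\delta/2}e^{-\eta\delta c'}t\big).
\end{equation}
Define $T_0$ by $kT_0\Lambda^{1+\eta\delta}e^{-\eta\delta c}=T$, and divide $\R\times\C\times\R$ by the screw motion
$$(y,z,t)\mapsto(y,e^{2\pi i/k}z,t+T_0),$$
which preserves $g_v$. The $k$ tubes $\{|P-p_j|<2r_1\}\times\R$ are permuted cyclically. They project to one embedded tube, whose core represents $k$ times the generator of the fundamental group. The coordinates \eqref{inner} identify this tube with an open subset of $W_{0,T}$.

As $\Lambda\to\infty$, the images of $\{|P-p_k|<r_1\}$ exhaust $W_{0,T}$. Fix $\Lambda$ so large that this image contains $\{R\leq\rho\}$ and the compact set outside which $g=G_\delta$. We also require that $R_{\delta/2}>1$ on $\{|P|>r_2/2\}$ in the coordinates \eqref{outer}.

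Define $g'$ to be $g$ on the tube and $\Lambda^2g_v$ elsewhere. The two metrics agree where $r_1\leq|P-p_k|<2r_1$. In the coordinates \eqref{outer}, $g'$ is a smooth even metric on some $W_{2\pi/k,T'}$, and it equals $G_{\delta/2}$ outside a compact set. The curvature operator of $\widehat{g'}$ lies in $\mathcal C$: over the tube by hypothesis, over $\mathcal N$ by Proposition~\ref{criterion}, and on the end by Lemma~\ref{model}. Hence $g'$ is $\frac\delta2$-standard. The change from \eqref{inner} to \eqref{outer} fixes the first coordinate and is affine in the other two. It therefore induces the required embedding of $n$-manifolds.

For (1), apply the same argument to the admissible function on all of $\R^3$. There are no tubes, and one divides by any translation in $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The group $\Gamma$ is an increasing union of infinite cyclic groups. So there are integers $k_j\geq1$ with
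$$\Gamma\cong\varinjlim\big(\Z\xrightarrow{k_1}\Z\xrightarrow{k_2}\Z\longrightarrow\cdots\big).$$
We construct $\delta^{(j)}$-standard metrics $g_j$ on $W_{0,T_j}$, with $\delta^{(j)}\leq\delta_1$, and compact domains
$$M_j=\{R\leq\rho_j\}\subset(\widehat W_{0,T_j},\widehat{g_j}).$$
Each $M_j$ is diffeomorphic to $B^{n-1}\times S^1$. Part (1) of Theorem~\ref{branch} gives $g_1$, and we take $\rho_1=1$.

Suppose that $g_j$ and $M_j$ are given. We carry out three operations, each time preserving a compact set which contains the image of $M_j$.
\begin{enumerate}
\item Apply part (2) of Theorem~\ref{branch} with $k=1$ until the exponent is at most $\delta_{k_j}$. Note that $W_{2\pi,T}=W_{0,T}$.
\item Apply part (2) of Theorem~\ref{branch} with $k=k_j$.
\item Apply Theorem~\ref{untwist}.
\end{enumerate}
This gives $g_{j+1}$ and an isometric embedding of $M_j$ into $(\widehat W_{0,T_{j+1}},\widehat{g_{j+1}})$ which induces multiplication by $k_j$ on $\pi_1$. The target is complete. Hence we can choose $\rho_{j+1}$ so that the interior of $M_{j+1}$ contains the closed $1$-neighborhood of the image of $M_j$.

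Let $M=\bigcup_jM_j$. It is a smooth Riemannian $n$-manifold with positive Ricci curvature and $8$-positive curvature operator. Every bounded subset lies in some compact $M_j$, so $M$ is complete. Every compact subset lies in some $M_j$, so $\pi_l(M)=\varinjlim\pi_l(M_j)$ for all $l$. This group is $\Gamma$ for $l=1$, and it vanishes for $l\geq2$. The theorem follows.
\end{proof}

\begin{proof}[Proofs of Corollary \ref{five} and Corollary \ref{PW}]
Take $\Gamma=\Q$ in Theorem~\ref{main}. The case $n=5$ is Corollary~\ref{five}. An $8$-positive operator is $m$-positive for every $m\geq8$, and $\lceil n/2\rceil\geq8$ when $n\geq15$. This gives Corollary~\ref{PW}.
\end{proof}

\begin{thebibliography}{BNPSW25}

\bibitem[BW08]{BW08} Christoph B\"ohm and Burkhard Wilking. Manifolds with positive curvature operators are space forms. \emph{Ann. of Math.}, 167:1079--1097, 2008.

\bibitem[BNPSW25]{BNPSW25} Kyle Broder, Jan Nienhaus, Peter Petersen, James Stanfield and Matthias Wink. Vanishing theorems for Hodge numbers and the Calabi curvature operator. arXiv:2503.06870.

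\bibitem[BNS23]{BNS23} Elia Bru\`e, Aaron Naber and Daniele Semola. Six dimensional counterexample to the Milnor conjecture. arXiv:2311.12155.

\bibitem[BNS25]{BNS25} Elia Bru\`e, Aaron Naber and Daniele Semola. Fundamental groups and the Milnor conjecture. \emph{Ann. of Math.}, 201:225--289, 2025.

\bibitem[GM69]{GM69} Detlef Gromoll and Wolfgang Meyer. On complete open manifolds of positive curvature. \emph{Ann. of Math.}, 90:75--90, 1969.

\bibitem[Liu13]{Liu13} Gang Liu. $3$-manifolds with nonnegative Ricci curvature. \emph{Invent. Math.}, 193:367--375, 2013.

\bibitem[Mil68]{Mil68} John Milnor. A note on curvature and fundamental group. \emph{J. Differential Geom.}, 2:1--7, 1968.

\bibitem[Nab80]{Nab80} Philippe Nabonnand. Sur les vari\'et\'es riemanniennes compl\`etes \`a courbure de Ricci positive. \emph{C. R. Acad. Sci. Paris S\'er. A--B}, 291:A591--A593, 1980.

\bibitem[Pan20]{Pan20} Jiayin Pan. A proof of Milnor conjecture in dimension $3$. \emph{J. Reine Angew. Math.}, 758:253--260, 2020.

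\bibitem[PaW22]{PaW22} Jiayin Pan and Guofang Wei. Examples of Ricci limit spaces with non-integer Hausdorff dimension. \emph{Geom. Funct. Anal.}, 32:676--685, 2022.

\bibitem[PW21]{PW21} Peter Petersen and Matthias Wink. New curvature conditions for the Bochner technique. \emph{Invent. Math.}, 224:33--54, 2021.

\bibitem[SS08]{SS08} Zhongmin Shen and Christina Sormani. The topology of open manifolds with nonnegative Ricci curvature. \emph{Commun. Math. Anal.}, Conference 1:20--34, 2008.

\bibitem[WY25]{WY25} Mingwei Wang and Xiaokui Yang. Weitzenb\"ock-Bochner-Kodaira formulas with quadratic curvature terms. arXiv:2509.00468.

\bibitem[Wei88]{Wei88} Guofang Wei. Examples of complete manifolds of positive Ricci curvature with nilpotent isometry groups. \emph{Bull. Amer. Math. Soc.}, 19:311--313, 1988.

\bibitem[Wil00]{Wil00} Burkhard Wilking. On fundamental groups of manifolds of nonnegative curvature. \emph{Differential Geom. Appl.}, 13:129--165, 2000.

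\bibitem[Win26]{Win26} Matthias Wink. A Thorpe trick for the Bochner technique. arXiv:2609.11653.

\end{thebibliography}

\end{document}
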